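\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{fact}[thm]{Fact}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{nota}[thm]{Notation}
\newtheorem{exs}[thm]{Examples}
\newtheorem{rem}[thm]{Remark}

\DeclareMathOperator{\End}{End}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cc}{\mathbf{c}}

\begin{document}

\title{The freeness problem for automaton groups and flat loops in graph planar algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that no algorithm decides whether a finite automaton generates a free group, even if the automaton is bireversible. This answers a question of Grigorchuk, Nekrashevych and Sushchanskii. The relations of a bireversible automaton are the loops occurring in the planar algebra of a commuting square, viewed inside a bipartite graph planar algebra, and we control them by enlarging the square. The same method shows that no algorithm recognizes the standard invariant of a commuting square of a certain fixed size.
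\end{abstract}
\tableofcontents

\section{Introduction}
An invertible finite automaton generates a group of automorphisms of a rooted tree. The word problem in such a group is solvable, so one can find all its relations of any given length. Grigorchuk, Nekrashevych and Sushchanskii asked whether there is an algorithm which decides if the group, or the semigroup, generated by an automaton is free \cite[Section 7.2]{GNS}. This is the \underline{freeness problem}. Even single examples are delicate. The first free groups generated by the states of an automaton were found by Glasner and Mozes \cite{GM}, and Aleshin's three state automaton was proved to generate a free group by Vorobets and Vorobets \cite{VV}. These automata are \underline{bireversible}.

The closest earlier result is that of D'Angeli, Rodaro and W\"achter \cite{DRW}, who proved that the freeness problem is undecidable for automaton semigroups and monoids. To our knowledge the problem for groups has remained open. Other problems about automaton groups are known to be undecidable, including the conjugacy problem \cite{SV} and the order problem \cite{Gil}, \cite{BM}.

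A bireversible automaton is the same thing as a biunitary permutation matrix, so it gives a commuting square and a subfactor \cite{KS}. Here the situation is similar. Each higher relative commutant of a commuting square can be computed by linear algebra, but determining all of them takes a separate argument in each case; see \cite{Bur} and the recent work \cite{BN}.

Jones and Penneys \cite{JP} showed that the relative commutants of a finite dimensional Markov inclusion form the graph planar algebra of its Bratteli diagram, and they embedded subfactor planar algebras there by adding strings. Our argument can also be phrased in graph planar algebras. All commuting squares with the same vertical inclusion give subspaces of one space of loops. A direct sum of squares gives the intersection of these subspaces, and we can make room for new summands by adding states which the old summands do not see. For an automaton, the loops which survive are its relations. We choose the summands so that all nontrivial loops are removed, unless a given word is trivial in a fixed finitely presented group. This yields our main result:

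\begin{thm*}
There is no algorithm which decides whether a bireversible automaton generates a free group.
\end{thm*}

The proof has three steps. In Section \ref{sec:add}, we adjoin sixteen states to an automaton which generates a free group. The new states commute with their conjugates by a prescribed set $Z$ of old words, and the new group is free if $Z$ is empty. In Subsection \ref{sec:cable}, we replace each state by a cable of strings, so that $Z$ is governed by a subgroup of a product of two free groups. In Subsection \ref{sec:input}, we choose this subgroup so that one cannot decide whether $Z$ is empty. These steps are written in terms of words, and no operator algebra is needed to check them. The dictionary with planar algebras is in Section \ref{sec:loops}.

The size of our automata grows with the input. In Section \ref{sec:fixed} we allow biunitaries which are not permutations, and then the graph planar algebra can be fixed. We obtain a single subfactor planar algebra which no algorithm can recognize among commuting squares of a fixed size (Theorem \ref{fixed}). We do not settle the finiteness problem for automaton groups, or the corresponding problem of deciding whether a commuting square has finite depth.

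\section{Automata and flat loops}\label{sec:loops}

\subsection{Bireversible automata}

\begin{nota}
We write $F(S)$ for the free group on a set $S$. A \underline{word} in $S$ is a finite sequence of elements of $S\cup S^{-1}$, not necessarily reduced. We set $[x,y]=xyx^{-1}y^{-1}$. The symbol $\one(\cdot)$ is $1$ if the enclosed statement holds and $0$ otherwise. The field with two elements is $\F_2$.
\end{nota}

\begin{defn}
An \underline{automaton} $\A$ consists of a finite set $S$ of \underline{states}, a finite set $Q$ of \underline{registers} (usually called the alphabet), and a map
$$S\times Q\longrightarrow Q\times S,\qquad (s,q)\longmapsto (s(q),s|_q).$$
It is \underline{bireversible} if
\begin{enumerate}
\item[(B1)] $q\mapsto s(q)$ is bijective for each $s$,
\item[(B2)] $s\mapsto s|_q$ is bijective for each $q$, and
\item[(B3)] the map $S\times Q\to Q\times S$ is bijective.
\end{enumerate}
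\end{defn}

All our automata will be bireversible. We extend the notation to words by
\begin{gather*}
s^{-1}(s(q))=q,\qquad s^{-1}|_{s(q)}=(s|_q)^{-1},\\
(ww')(q)=w(w'(q)),\qquad (ww')|_q=w|_{w'(q)}\,w'|_q .
\end{gather*}
These rules are compatible with free reduction. One should picture the register travelling along the word from right to left, changing each state it passes.

\begin{defn}
The group $F(S)$ acts on finite sequences of registers by
$$w(q_1q_2\cdots q_m)=w(q_1)\,w|_{q_1}(q_2\cdots q_m).$$
The \underline{group of the automaton} is the image $G(\A)$ of this action. A word which acts trivially is a \underline{relation}, and $R(\A)$ denotes the set of relations. We call $\A$ \underline{free} if $F(S)\to G(\A)$ is injective. The \underline{move} associated to $q\in Q$ is the map $h_q\colon w\mapsto w|_q$.
\end{defn}

\begin{fact}\label{basic}
\begin{enumerate}
\item[(1)] For words with a fixed sequence of exponents, $(w,q)\mapsto (w(q),w|_q)$ is a bijection. Each move permutes these words and takes reduced words to reduced words.
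\item[(2)] $R(\A)$ is the largest set of words which fixes every register and is stable under every move. It is invariant under the group $\HH$ generated by the moves.
\item[(3)] If $x,x'$ have different images in $G(\A)$, there are a product $h$ of moves and a register $q$ with $h(x)(q)\neq h(x')(q)$.
\end{enumerate}
\end{fact}
\begin{proof}
Conditions (B1)--(B3) for $S$ imply the same conditions for $S^{-1}$. The bijections in (1) are then inverted one letter at a time. If two adjacent letters $xx'$ cancel after a move, where $x'$ is read at the register $q$, then $x|_{x'(q)}=x'^{-1}|_{x'(q)}$, so $x=x'^{-1}$.

The $m$th entry of $w(q_1\cdots q_m)$ is $(h_{q_{m-1}}\cdots h_{q_1}(w))(q_m)$. This gives (3) and the first part of (2). A move maps the finite set of relations of a given length injectively into itself, so its inverse also preserves that set.
\end{proof}

\begin{defn}
The \underline{sum} of automata with the same states is obtained by taking the disjoint union of their sets of registers. If $S$ comes with a map to a set of \underline{types}, we say $\A$ \underline{preserves types} if $s|_q$ always has the same type as $s$.
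\end{defn}

A sum of bireversible automata is bireversible. A relation of a sum is a relation of each summand, so a sum with a free summand is free.

\subsection{Biunitaries and the graph planar algebra}

Let $\Gamma_S$ be the bipartite graph with two vertices and edge set $S$, and let $G_\bullet$ be its graph planar algebra. A loop of length $2k$ based at the even vertex is an alternating word $s_1s_2^{-1}\cdots s_{2k-1}s_{2k}^{-1}$. These loops form a basis of $G_{k,+}=(\C^S)^{\otimes 2k}$.

\begin{defn}
Let $H$ be a finite dimensional Hilbert space. A matrix $U=\sum e_{ts}\otimes U_{ts}\in\End(\C^S)\otimes\End(H)$ is \underline{biunitary} if both $U$ and $\overline U=\sum e_{ts}\otimes U_{ts}^*$ are unitary. Let $U^{(k)}=U_1\overline U_2U_3\cdots$ be the alternating product of $k$ factors on $(\C^S)^{\otimes k}\otimes H$, where the $j$th factor acts on the $j$th copy of $\C^S$ and on $H$. A vector $v\in G_{k,+}$ is \underline{flat} if $U^{(2k)}(v\otimes\xi)=v\otimes\xi$ for all $\xi\in H$.
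\end{defn}

A vector is flat for a direct sum $U\oplus U'$ on $\C^S\otimes(H\oplus H')$ if and only if it is flat for both summands. (Intersections of standard invariants of commuting squares are studied in \cite{Nic}.) A biunitary gives a commuting square
$$
\begin{matrix}
\End(\C^S)\otimes 1&\subset&\End(\C^S\otimes H)\\
\cup&&\cup\\
\C&\subset&U^*(1\otimes\End(H))U,
\end{matrix}
$$
and iterating the basic construction horizontally gives a hyperfinite subfactor of index $|S|^2$ when $\dim H>1$. The following description of its planar algebra is known; see \cite[Section 2.11]{Jon}.

\begin{prop}\label{flat}
Suppose the identity matrix, with $H=\C$, is a direct summand of $U$. Then the planar algebra $P^U_\bullet$ of the subfactor is a planar subalgebra of $G_\bullet$, and $P^U_{k,+}$ is the space of flat vectors.
\end{prop}
\begin{proof}
The tower of $\C\subset\End(\C^S)$ consists of the algebras $\End((\C^S)^{\otimes k})$. By Ocneanu compactness \cite[Section 5.7]{JS}, the $k$th relative commutant of the subfactor consists of those $x$ in the $k$th algebra for which $x\otimes 1$ commutes with $U^{(k)*}(1\otimes\End(H))U^{(k)}$. This says $U^{(k)}(x\otimes 1)=(x'\otimes1)U^{(k)}$ for some $x'$, and the trivial summand forces $x'=x$. Regarding $x$ as an element of $G_{k,+}$, this is flatness.

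The inclusion $\C\subset\End(\C^S)$ is strongly Markov, and it shares its Jones projections, conditional expectations and a Pimsner-Popa basis with the subfactor. By \cite[Section 2]{JP}, these data determine the canonical planar algebra. By \cite[Section 3]{JP}, the canonical planar algebra of $\C\subset\End(\C^S)$ is $G_\bullet$.
\end{proof}

\begin{exs}\label{examples}
\begin{enumerate}
\item[(1)] For a map $\rho\colon S\to U(H)$, the matrix $\sum e_{ss}\otimes\rho(s)$ is biunitary. Its flat vectors are spanned by the loops $w$ with $\rho(w)=1$.
\item[(2)] A unitary $g$ on $\C^S$ is biunitary with $H=\C$. Its flat vectors are those fixed by $g\otimes\overline g\otimes\cdots\otimes g\otimes\overline g$.
\item[(3)] A bireversible automaton gives the biunitary $s\otimes q\mapsto s|_q\otimes s(q)$, and $U^{(2k)}(w\otimes q)=w|_q\otimes w(q)$. A vector is flat exactly when it is invariant under the moves and every loop in its support fixes every register. By Fact \ref{basic}, the flat vectors are spanned by the sums over $\HH$-orbits of loops which are relations.
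\end{enumerate}
\end{exs}

\begin{rem}\label{contractible}
We may add to an automaton a state $1$ and a register, both of which change nothing and are never changed. This does not affect its group. Deleting the letter $1$ identifies $\pi_1(\Gamma_{S\sqcup\{1\}})$ with $F(S)$. So the original automaton is free if and only if every loop occurring in the resulting planar algebra $P^U_\bullet$ is contractible.
\end{rem}

\section{Adding states to a free automaton}\label{sec:add}

\subsection{The construction}

\begin{nota}\label{data}
For this section, fix the following data:
\begin{enumerate}
\item[(1)] a free bireversible automaton $\B$ with states $S$ and registers $Q$;
\item[(2)] a subset $Q'\subset Q$ which is invariant under all states. Let $\B'$ be the restriction of $\B$ to $Q'$, and let $K\subset F(S)$ be the kernel of $F(S)\to G(\B')$. We assume $h_q(K)\subset K$ for \emph{all} $q\in Q$;
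\item[(3)] a homomorphism $\chi\colon F(S)\to\F_2$ with $\chi(s|_q)=\chi(s)$ for all $s\in S$ and $q\in Q$.
\end{enumerate}
We allow $Q'=\emptyset$, in which case $K=F(S)$. Set
$$Z=\{w\in K\mid \chi(w)=1\}.$$
This set is stable under the moves of $\B$.

Let $C=\F_2^2\times\F_2^2$ be the set of \underline{colours}. We write a colour as $c=(u,z)$ with $z=(z',z'')$.
\end{nota}

\begin{defn}\label{plus}
Let $\B^+$ be the sum of the following automata with states $S\sqcup C$.
\begin{enumerate}
\item[(A1)] The registers are $Q$. States in $S$ behave as in $\B$. States in $C$ fix the registers and are unchanged.
\item[(A2)] For each permutation $\pi$ of $C$, an automaton with one register, which leaves $S$ unchanged and applies $\pi$ to $C$.
\item[(A3)] For each $y\in Q$, an automaton with registers $Q$. States in $S$ act on the registers as in $\B$ but are unchanged. States in $C$ fix the registers, and
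$$(u,z',z'')|_q=(u,\,z',\,z''+\one(q=y)z').$$
\item[(A4)] An automaton with registers $Y\times\F_2$ for each of the following triples $(Y,y,y')$:
\begin{enumerate}
\item[(i)] $Y=Q'$, with $S$ acting as in $\B$, and $y\neq y'$ in $Q'$;
\item[(ii)] $Y=\F_2$, with $s\in S$ acting by adding $\chi(s)$, and $y=y'=0$.
\end{enumerate}
States in $S$ act on the first coordinate and are unchanged. For $c=(u,z',z'')$,
$$c(q,r)=(q,\,r+\one(q=y)z'),\qquad c|_{(q,r)}=(u,\,z',\,z''+\one(q=y')r).$$
\end{enumerate}
\end{defn}

Each summand is bireversible. Only (B3) for the colours in (A4) needs comment: the output determines $q$, $u$ and $z'$, then $r$, and then $z''$.

\subsection{The commutation relations}

\begin{prop}\label{commute}
If $w\in Z$ and $c,c'\in C$, then $c$ and $wc'w^{-1}$ commute in $G(\B^+)$.
\end{prop}
\begin{proof}
Call a pair $(x_1,x_2)=(c,wc'w^{-1})$ of this form \underline{special}. We claim that for each register $p$ of $\B^+$,
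\begin{gather*}
x_1(x_2(p))=x_2(x_1(p)),\qquad x_1|_{x_2(p)}=x_1|_p,\qquad x_2|_{x_1(p)}=x_2|_p,
\end{gather*}
and that $(x_1|_p,x_2|_p)$ is special. Given the claim, $(x_1x_2)|_p=x_1|_p\,x_2|_p$ and $(x_2x_1)|_p=x_2|_p\,x_1|_p$. By induction on $m$, $x_1x_2$ and $x_2x_1$ then agree on all sequences of $m$ registers.

In (A1)--(A3), both $x_1$ and $x_2$ fix every register, so the three equations hold. In (A1), the move replaces $w$ by $w|_{w^{-1}(p)}\in Z$ and keeps the colours. In all other summands, it keeps $w$ and may change the colours. So the new pair is always special.

In (A4), let $p=(q,r)$. Both $x_1$ and $x_2$ fix $q$ and add a constant to $r$, which gives the first equation. In case (i), $w\in K$ fixes $q$, so $c$ and $c'$ are both read at $q$. If $q=y$, then $q\neq y'$, so neither $x_i|_p$ depends on $r$. If $q\neq y$, neither $x_i$ changes $r$. In case (ii), $c$ is read at $q$ and $c'$ at $q+1$. So one of $x_1,x_2$ neither changes $r$ nor is changed itself, whatever $r$ is. In each case the last two equations follow.
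\end{proof}

\subsection{Words which are not relations}

\begin{nota}
Fix $n\geq1$, signs $\varepsilon_1,\dots,\varepsilon_n$, and reduced words $f_0,\dots,f_n$ in $S$ with
\begin{equation}\label{notinZ}
f_i\notin Z\quad\text{for }0<i<n.
\end{equation}
For $\cc=(c_1,\dots,c_n)\in C^n$ with $c_j=(u_j,z'_j,z''_j)$, set
$$W(\cc)=f_n\,c_n^{\varepsilon_n}\,f_{n-1}\cdots f_1\,c_1^{\varepsilon_1}\,f_0,\qquad x_j=f_{j-1}\cdots f_0.$$
We regard $z'=(z'_j)$ and $z''=(z''_j)$ as vectors in $\F_2^n$.

Let $\mathcal G$ be the group of permutations $g$ of $C^n$ for which some element of the group $\HH$ of $\B^+$ takes $W(\cc)$ to $W(g\cc)$ for all $\cc$. By Fact \ref{basic}, $\mathcal G$ preserves both the property that $W(\cc)$ is reduced and the property that it is a relation.
\end{nota}

By (A2), $\mathcal G$ contains every permutation of $C$, applied to all coordinates at once. We call an $n\times n$ matrix $A$ over $\F_2$ \underline{available} if $\mathcal G$ contains the map which replaces $z''$ by $z''+Az'$ and changes nothing else.

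\begin{lem}\label{available}
\begin{enumerate}
\item[(1)] If $0<i<n$ and $f_i\neq1$, there is an available diagonal matrix $D$ with $D_{ii}\neq D_{i+1,i+1}$.
\item[(2)] If $0<i<n$, there is an available lower triangular matrix $A$ with $A_{i+1,i}=1$. If $f_i=1$ and $\varepsilon_i=\varepsilon_{i+1}$, we may also take $A_{ii}=A_{i+1,i+1}$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $h$ be a product of moves from (A1). It changes the words $f_j$ and leaves the colours alone. Moves from (A3) and (A4) do the opposite. So applying $h$, then one of the latter moves, and then $h^{-1}$ gives an element of $\mathcal G$. If the middle move starts at $q$, or at $(q,0)$ in (A4), then the $j$th colour is read when this coordinate of the register equals
$$q_j=h(x_j)(q).$$

For (A3), we get the diagonal matrix $D_{jj}=\one(q_j=y)$. If $f_i\neq 1$, then $x_i$ and $x_{i+1}=f_ix_i$ differ in $G(\B)$, because $\B$ is free. By Fact \ref{basic} we can choose $h$ and $q$ with $q_i\neq q_{i+1}$. Taking $y=q_i$ proves (1).

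For (A4), the second coordinate of the register just before the $j$th colour is $\sum_{k<j}\one(q_k=y)z'_k$. Using the rule for inverse states when $\varepsilon_j=-1$, we get the lower triangular matrix
$$A_{jk}=\one(q_k=y)\one(q_j=y')\quad(k<j),\qquad A_{jj}=\one(\varepsilon_j=-1)\one(q_j=y=y').$$
If $\chi(f_i)=0$, use case (ii) with $h=1$ and $q=\chi(x_i)$. Then $q_i=q_{i+1}=0$, and $A$ has both required properties. If $\chi(f_i)=1$, then $f_i\notin K$ by \eqref{notinZ}. So $x_i$ and $x_{i+1}$ differ in $G(\B')$, and we can choose $h$ and $q\in Q'$ with $q_i\neq q_{i+1}$. Use case (i) with $y=q_i$ and $y'=q_{i+1}$.
\end{proof}

\begin{defn}
We say $\cc$ is \underline{visibly reduced up to $m$} if there is no $i$ with $0<i<m$ such that $f_i=1$, $\varepsilon_i\neq\varepsilon_{i+1}$ and $u_i=u_{i+1}$.
\end{defn}

The next lemma is a version of the classical fact that the Magnus expansion detects reduced words.

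\begin{lem}\label{transitive}
Suppose $\cc$ is visibly reduced up to $m$. Then we can give $z_1,\dots,z_m$ any values by applying an element of $\mathcal G$ which does not change $u_1,\dots,u_n$.
\end{lem}
\begin{proof}
Fix $u_1,\dots,u_n$. The following elements of $\mathcal G$ preserve these values and act affinely on $(z',z'')$:
\begin{enumerate}
\item[(a)] adding $(1,\dots,1)$ to $z'$, and exchanging $z'$ with $z''$;
\item[(b)] the maps $z''\mapsto z''+Az'$, where $A$ is one of the matrices of Lemma \ref{available}, or the diagonal matrix $A_{jj}=\one(u_j=u)$ for some $u\in\F_2^2$.
\end{enumerate}
The maps in (a) and the last maps in (b) come from permutations of $C$. All these matrices are lower triangular, so the maps act on the first $m$ coordinates and generate a group $L$ of affine transformations of $\F_2^m\times\F_2^m$.

Let $V$ be the space of $v\in\F_2^m$ such that translation by $(v,0)$ lies in $L$. By (a), $(1,\dots,1)\in V$, and $v\in V$ if and only if translation by $(0,v)$ lies in $L$. Conjugating translation by $(v,0)$ with a map in (b) gives translation by $(v,Av)$. Hence $V$ is invariant under each matrix $A$ in (b), truncated to size $m$.

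It suffices to show $V=\F_2^m$. We show by induction that for each $i\leq m$, $V$ contains a vector whose first nonzero coordinate is the $i$th. The vector $(1,\dots,1)$ settles $i=1$. Let $v$ be such a vector for some $i<m$, and take $A$ from Lemma \ref{available}(2).

If $f_i=1$ and $u_i=u_{i+1}$, then $\varepsilon_i=\varepsilon_{i+1}$ by hypothesis. So we may assume $A_{ii}=A_{i+1,i+1}$. Then $(A+A_{ii}I)v$ has its first nonzero coordinate at $i+1$.

Otherwise $V$ is invariant under a diagonal matrix $D$ with $D_{ii}\neq D_{i+1,i+1}$. This comes from Lemma \ref{available}(1) if $f_i\neq1$, and from (b) if $u_i\neq u_{i+1}$. Replacing $D$ by $I+D$ if necessary, we may assume $D_{ii}=1$. Then $(I+D)ADv$ has its first nonzero coordinate at $i+1$.
\end{proof}

\begin{prop}\label{norelation}
Under assumption \eqref{notinZ}, a reduced word $W(\cc)$ is not a relation of $\B^+$.
\end{prop}
\begin{proof}
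We first show by induction on $m$ that the $\mathcal G$-orbit of $\cc$ contains an element which is visibly reduced up to $m$. There is nothing to prove for $m=1$. Suppose $\cc$ is visibly reduced up to $m<n$ but not up to $m+1$. Then $f_m=1$, $\varepsilon_m\neq\varepsilon_{m+1}$ and $u_m=u_{m+1}$. By Lemma \ref{transitive}, we may arrange that $z_j=u_j$ for all $j\leq m$, without changing any $u_j$. The word is still reduced, so $z_m\neq z_{m+1}$. Now apply the permutation $(u,z)\mapsto(z,u)$ of $C$. The result is visibly reduced up to $m+1$.

We may therefore assume $\cc$ is visibly reduced up to $n$. By Lemma \ref{transitive}, we may also assume $z'=(1,0,\dots,0)$. In case (ii) of (A4), $W(\cc)$ sends the register $(\chi(x_1),0)$ to a register with second coordinate $1$. So it is not a relation.
\end{proof}

\begin{thm}\label{dichotomy}
If $Z=\emptyset$, then $\B^+$ is free. If $Z\neq\emptyset$, then $G(\B^+)$ contains the direct product of two nonabelian free groups.
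\end{thm}
\begin{proof}
A nonempty reduced word in $S$ is not a relation, by (A1) and the freeness of $\B$. If $Z=\emptyset$, Proposition \ref{norelation} applies to all other nonempty reduced words.

In any case $1\notin Z$, so Proposition \ref{norelation} shows that $C$ freely generates a subgroup $E$ of $G(\B^+)$. If $w\in Z$, then $E$ commutes with $wEw^{-1}$ by Proposition \ref{commute}. These subgroups intersect trivially since $E$ has trivial center.
\end{proof}

\begin{cor}\label{freetypes}
Given a finite set $T$, we can compute a free bireversible automaton $\mathcal F_T$ with states $T\times C$ which preserves types, where $(t,c)$ has type $t$.
\end{cor}
\begin{proof}
Start with no states and one register. Apply Definition \ref{plus} once for each element of $T$, with $Q'=\emptyset$ and $\chi=0$. Then $Z=\emptyset$ at each step. The moves of $\B^+$ preserve $C$, and they either leave a state of $S$ unchanged or change it by a move of $\B$.
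\end{proof}

\section{The freeness problem}

\subsection{Cabling}\label{sec:cable}

\begin{prop}\label{cable}
Given finite sets $T,\Sigma$ and homomorphisms $\varphi_1,\varphi_2\colon F(T)\to F(\Sigma)$ and $\chi_0\colon F(T)\to\F_2$, we can compute data as in Notation \ref{data} such that $Z=\emptyset$ if and only if $\chi_0$ vanishes on $\ker\varphi_1\cap\ker\varphi_2$.
\end{prop}
\begin{proof}
Write each $\varphi_i(t)$, $t\in T$, as a word in $\Sigma$. A \underline{colouring} of this word is a word in $\Sigma\times C$ which projects to it. Let $S_1$ be the finite set of triples $(t,w_1,w_2)$, where $w_i$ is a colouring of $\varphi_i(t)$, and let $S=S_1\times C$. Define homomorphisms on $F(S)$ by
$$\widetilde\varphi_i(t,w_1,w_2,c)=w_i\in F(\Sigma\times C),\qquad \chi(t,w_1,w_2,c)=\chi_0(t).$$

For $i=1,2$, let $\A_i$ be the following automaton with states $S$. Its registers are a copy $Q_i$ of the registers of $\mathcal F_\Sigma$. For $s=(t,w_1,w_2,c)$ we set $s(q)=w_i(q)$, and we obtain $s|_q$ by replacing $w_i$ with $w_i|_q$. This is again a colouring of $\varphi_i(t)$, as $\mathcal F_\Sigma$ preserves types. By Fact \ref{basic}(1), $\A_i$ is bireversible.

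Let $\B$ be the sum of $\A_1$, $\A_2$ and $\mathcal F_{S_1}$, and let $Q'=Q_1\sqcup Q_2$. Then $\B$ is free because $\mathcal F_{S_1}$ is. No move changes the entry $t$ of a state, so $\chi(s|_q)=\chi(s)$. For $w\in F(S)$ and a register $q$ of $\B$,
$$\widetilde\varphi_i(w|_q)=\begin{cases}\widetilde\varphi_i(w)|_q&\text{if }q\in Q_i,\\ \widetilde\varphi_i(w)&\text{otherwise.}\end{cases}$$
Hence $\ker\widetilde\varphi_1\cap\ker\widetilde\varphi_2$ is stable under all moves of $\B$. It fixes $Q'$ pointwise, so it is contained in $K$. Conversely, $w$ acts on sequences from $Q_i$ as $\widetilde\varphi_i(w)$ does, and $\mathcal F_\Sigma$ is free. So
$$K=\ker\widetilde\varphi_1\cap\ker\widetilde\varphi_2,$$
and all the conditions of Notation \ref{data} hold.

The projection $F(S)\to F(T)$ maps $K$ into $\ker\varphi_1\cap\ker\varphi_2$. It maps onto this intersection, since using one fixed colour everywhere lifts each element of the intersection to $K$. As $\chi$ is the pullback of $\chi_0$, the result follows.
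\end{proof}

\subsection{An undecidable input}\label{sec:input}

By the Novikov-Boone theorem, we may fix a finitely presented group $\Lambda=\langle\Sigma_0\mid R\rangle$ with unsolvable word problem. The next lemma combines Mihailova's fibre product \cite{Mih} with a central extension, as in the proofs that second homology is not computable \cite{Gor}.

\begin{lem}\label{input}
Given a word $v$ in $\Sigma_0$, we can compute $T,\Sigma,\varphi_1,\varphi_2,\chi_0$ as in Proposition \ref{cable} such that $\chi_0$ vanishes on $\ker\varphi_1\cap\ker\varphi_2$ if and only if $v\neq1$ in $\Lambda$.
\end{lem}
\begin{proof}
Let $\Sigma=\Sigma_0\sqcup\{a,b\}$, $v'=[v,a]$ and $T=\Sigma\sqcup R\sqcup\{t\}$. Define $(\varphi_1,\varphi_2,\chi_0)$ on generators by
$$\sigma\mapsto(\sigma,\sigma,0)\quad(\sigma\in\Sigma),\qquad r\mapsto(r,1,0)\quad(r\in R),\qquad t\mapsto([v',b],1,1).$$

If $v=1$ in $\Lambda$, then $[v',b]=\prod_jg_jr_j^{\pm1}g_j^{-1}$ in $F(\Sigma)$ for some $g_j\in F(\Sigma)$ and $r_j\in R$. Read the right side as an element $w$ of $F(T)$. Then $wt^{-1}$ lies in both kernels, and $\chi_0(wt^{-1})=1$.

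If $v\neq1$, then $v'$ has infinite order in $\Lambda*\langle a\rangle$. Let $\zeta$ have order $2$. The assignment $v'\mapsto v'\zeta$, $\zeta\mapsto\zeta$ is an automorphism of the subgroup $\langle v'\rangle\times\langle\zeta\rangle$ of $(\Lambda*\langle a\rangle)\times\langle\zeta\rangle$. Let $E$ be the corresponding HNN extension, with stable letter $b$. In $E$, the element $\zeta$ is central and nontrivial, and $[v',b]=\zeta$. The natural map $\psi\colon F(\Sigma)\to E$ satisfies
$$\psi(\varphi_1(w))=\psi(\varphi_2(w))\,\zeta^{\chi_0(w)}$$
for the generators of $F(T)$, and hence for all $w$. So $\chi_0$ vanishes on $\ker\varphi_1\cap\ker\varphi_2$.
\end{proof}

\subsection{The main theorem}

\begin{thm}\label{main}
Given a word $v$ in $\Sigma_0$, we can compute a bireversible automaton $\A_v$ such that
\begin{enumerate}
\item[(1)] if $v\neq1$ in $\Lambda$, then $G(\A_v)$ is freely generated by the states, and
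\item[(2)] if $v=1$ in $\Lambda$, then $G(\A_v)$ contains the direct product of two nonabelian free groups.
\end{enumerate}
Hence no algorithm decides whether the group of a bireversible automaton is free, whether it is freely generated by the states, whether it is hyperbolic, or whether it contains $\Z^2$.
\end{thm}
\begin{proof}
Apply Lemma \ref{input} and Proposition \ref{cable}, and set $\A_v=\B^+$. Statements (1) and (2) follow from Theorem \ref{dichotomy}. A group containing $\Z^2$ is neither free nor hyperbolic.
\end{proof}

By Remark \ref{contractible}, we have the following:

\begin{cor}
No algorithm decides whether the planar algebra of a biunitary permutation matrix is supported on the contractible loops of its graph planar algebra.
\end{cor}

\section{A fixed graph planar algebra}\label{sec:fixed}

We now use the first two kinds of summands in Examples \ref{examples}. Unitary matrices take over the work of the cables, and $SU(2)$ takes over the work of the colours.

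\subsection{Noncrossing pairings}

Let $e_+,e_-$ be the standard basis of $\C^2$. For a pairing $\pi$ of a finite ordered set, let $e_\pi$ be the tensor product of copies of $e_+\otimes e_--e_-\otimes e_+$ over the pairs. Recall that the $e_\pi$ with $\pi$ noncrossing form a basis of the $SU(2)$-invariant tensors. The \underline{support} of a tensor is the set of sign sequences at which it has a nonzero coefficient.

\begin{fact}\label{weight}
Let $v$ be an $SU(2)$-invariant tensor and $I$ a set of tensor factors. If the signs in $I$ sum to zero on the support of $v$, then $v$ is invariant under $SU(2)$ acting on $I$ alone.
\end{fact}
\begin{proof}
The tensor is fixed by the diagonal torus acting on $I$. By invariance, it is fixed by every conjugate of this torus acting on $I$, and these conjugates generate $SU(2)$.
\end{proof}

The next lemma is in the spirit of the topological generation results of \cite{Chi}.

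\begin{lem}\label{noncrossing}
Partition $\{1,\dots,n\}$ into \underline{families}, and let $y_j$ be the family of $j$. Suppose $v\in(\C^2)^{\otimes n}$ is $SU(2)$-invariant, and $y_1^{\eta_1}\cdots y_n^{\eta_n}=1$ in the free group on the families for every $\eta$ in the support of $v$. Then $v$ is a linear combination of vectors $e_\pi$, where $\pi$ is noncrossing and pairs only points in the same family.
\end{lem}
\begin{proof}
We induct on $n$. The case of at most one family is the basis theorem above. Otherwise, choose a family $B$. By Fact \ref{weight}, $v$ is invariant under $SU(2)$ acting on $B$, and hence also on its complement. Write $v=\sum_\pi e_\pi\otimes v_\pi$, where $\pi$ runs over the noncrossing pairings of the complement, and each $v_\pi$ is an invariant tensor on $B$.

Fix signs $\beta$ on $B$, and subdivide the other families according to the height $\sum_{i\in B,\,i<j}\beta_i$ of a point $j$. The kernel of the retraction of the free group onto the cyclic group generated by $B$ is freely generated by the conjugates $B^kyB^{-k}$, $y\neq B$. So $\sum_\pi v_\pi(\beta)e_\pi$ satisfies the hypothesis for the subdivided families. By induction, $v_\pi(\beta)\neq0$ implies that $\pi$ pairs only points in the same family, and that the signs $\beta_i$ under each arc of $\pi$ sum to zero.

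By Fact \ref{weight}, $v_\pi$ is then invariant under $SU(2)$ acting on the points of $B$ under any one arc. It is therefore invariant under $SU(2)$ acting on the points of $B$ in any one region cut out by $\pi$. So it is a combination of noncrossing pairings within these regions, and such pairings do not cross $\pi$.
\end{proof}

\subsection{The commuting squares}

By Mihailova's theorem \cite{Mih}, there is a subgroup $M=\langle g_1,\dots,g_m\rangle$ of the direct product $D$ of two free groups of rank two such that membership in $M$ is undecidable. Let $\alpha,\beta$ be a basis of $\Z^2$, and set $A=D*\Z^2$.

\begin{fact}
The group $A$ has a faithful finite dimensional unitary representation with algebraic entries.
\end{fact}
\begin{proof}
We recall an argument due to Agol. As a right-angled Artin group, $A$ embeds in a right-angled Coxeter group \cite{DJ}. Consider the form with $1$ on the diagonal, $0$ for commuting pairs of Coxeter generators, and $-\lambda$ for the other pairs. The associated reflection representation is faithful for $\lambda\geq1$ \cite{Vin}. Take $\lambda=(1+\sqrt2)^N$. For large $N$, the Galois conjugate form is positive definite, and the conjugate representation is still faithful.
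\end{proof}

\begin{defn}
Let $S=\{1,t_1,\dots,t_m,a_+,a_-,b_+,b_-\}$ and $F=F(t_1,\dots,t_m)$. Map $S$ to $F*\langle a\rangle*\langle b\rangle$ by $1\mapsto1$, $t_i\mapsto t_i$, $a_\pm\mapsto a^{\pm1}$ and $b_\pm\mapsto b^{\pm1}$. Given $g\in D$, choose homomorphisms from this free group to $A$ as follows:
\begin{enumerate}
\item[(1)] $\rho_1$ kills $b$ and is injective on $F*\langle a\rangle$;
\item[(2)] $\rho_2$ kills $a$ and is injective on $F*\langle b\rangle$;
\item[(3)] $\rho_3(t_i)=g_i$, $\rho_3(a)=\alpha$ and $\rho_3(b)=g\beta g^{-1}$.
\end{enumerate}
Only $\rho_3$ depends on $g$. Let $SU(2)\times SU(2)$ act on $\C^S$, the first factor on the span of $a_\pm$ and the second on the span of $b_\pm$. Fix a finite set of algebraic elements which contains the identity and generates a dense subgroup. Let $U_g$ be the direct sum of the biunitaries given by $\rho_1,\rho_2,\rho_3$ and by these elements, as in Examples \ref{examples}.
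\end{defn}

The matrices $U_g$ have a fixed size and entries in a fixed number field, and they can be computed from $g$.

\begin{thm}\label{fixed}
There is a planar subalgebra $P_\bullet\subset G_\bullet$ such that $P^{U_g}_\bullet=P_\bullet$ if $g\notin M$, while $\dim P^{U_g}_{k,+}>\dim P_{k,+}$ for some $k$ if $g\in M$. Hence no algorithm decides whether a commuting square of this size has standard invariant $P_\bullet$, or whether it has the same principal graph as $P_\bullet$.
\end{thm}
\begin{proof}
By Proposition \ref{flat}, we must find the flat vectors. The \underline{shape} of a loop is obtained by forgetting the subscripts $\pm$. Every summand of $U_g$ preserves shapes, so we treat one shape at a time. The loops of a given shape span a tensor product of copies of $\C^2$, one for each letter $a$ or $b$. For inverted letters, we identify the conjugate representation of $SU(2)$ with $\C^2$. Then $e_\pm$ always contributes the exponent $\pm1$ to the image of the loop in $F*\langle a\rangle*\langle b\rangle$.

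The \underline{position} of a letter is the product in $F$ of the letters $t_i^{\pm1}$ to its left. Consider the shapes whose letters $t_i^{\pm1}$ have product $1$. Let $P_{k,+}$ be spanned by the vectors $e_\pi$ in these shapes, where $\pi$ is noncrossing, pairs $a$'s with $a$'s and $b$'s with $b$'s, and pairs only letters in the same position. These vectors are $SU(2)\times SU(2)$-invariant. Cancelling innermost pairs shows that every loop in their support is trivial in $F*\langle a\rangle*\langle b\rangle$. So they are flat for every $U_g$.

Suppose $g\notin M$, and let $v\neq0$ be flat and of a single shape. Write
$$v=\sum c_{\pi\sigma}\,e_\pi\otimes e_\sigma,$$
where $\pi$ and $\sigma$ run over the noncrossing pairings of the $a$'s and of the $b$'s respectively. The coefficients are unique. Flatness for $\rho_1$ shows that the letters $t_i^{\pm1}$ have product $1$. The conjugates of $a$ by $F$ are free, so it also lets us apply Lemma \ref{noncrossing} to the $a$'s, for each fixed choice of signs on the $b$'s, with positions as families. Thus $c_{\pi\sigma}=0$ unless $\pi$ respects positions. Using $\rho_2$, the same holds for $\sigma$.

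The normal closure of $\Z^2$ in $A$ is the free product of the groups $x\Z^2x^{-1}$, $x\in D$. Under $\rho_3$, the conjugates of $a$ by $F$ go to elements $x\alpha x^{-1}$ with $x\in M$. The conjugates of $b$ go to elements $x\beta x^{-1}$ with $x\in Mg$. These two cosets are disjoint. So there is a homomorphism from the normal closure to $F(a,b)$ sending all the former elements to $a$ and all the latter to $b$. Hence every loop in the support of $v$ becomes trivial in $F(a,b)$ when the letters $t_i^{\pm1}$ are deleted. Lemma \ref{noncrossing}, with two families, now shows that $c_{\pi\sigma}=0$ if $\pi$ crosses $\sigma$. So $v\in P_{k,+}$. Since a planar subalgebra is determined by its spaces $P_{k,+}$, all $g\notin M$ give the same planar algebra $P_\bullet$.

Suppose $g\in M$, and choose $w\in F$ with $\rho_3(w)=g^{-1}$. Insert letters $1^{\pm1}$ to make the shape $a\,wbw^{-1}\,a\,wbw^{-1}$ alternating. Let $v$ be the tensor of this shape which pairs the two $a$'s and pairs the two $b$'s. It is $SU(2)\times SU(2)$-invariant, and its loops map to the commutators $[a^{\pm1},wb^{\pm1}w^{-1}]$. These are killed by $\rho_1$ and $\rho_2$. They are killed by $\rho_3$ because $\rho_3(wbw^{-1})=\beta$. So $v$ is flat. This shape has no admissible noncrossing pairing, so $v\notin P_{k,+}$.

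The last statement follows since the principal graph, with its base point, determines the dimensions of the spaces $P_{k,+}$.
\end{proof}

\begin{rem}
The subfactors in Theorem \ref{fixed} are reducible, of index $(m+5)^2$. The theorem does not address whether one can decide if a commuting square has Temperley-Lieb standard invariant.
\end{rem}

\end{document}
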